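\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\U}{{\mathrm U}}
\newcommand{\Z}{{\mathrm Z}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\sK}{{\mathscr K}}
\newcommand{\sB}{{\mathscr B}}
\newcommand{\Gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovl}{\overline}
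\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\setlist[enumerate]{leftmargin=*}

\title{The Massey vanishing conjecture fails for $\QQ(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Massey vanishing conjecture of Mináč and Tân holds for number fields, by a theorem of Harpaz and Wittenberg. We show that it fails for $\QQ(t)$ and for $\QQ_3(t)$. More generally, a finitely generated field that embeds in a tamely ramified finite extension of $\QQ_3$ satisfies the conjecture if and only if it is a number field.
\end{abstract}

\maketitle

\section{Introduction}

The mod $p$ cohomology ring of the absolute Galois group $\Gam_K$ of a field $K$ records the quadratic parts of the relations in its maximal pro-$p$ quotient. Massey products give access to the terms of higher degree. Let $\chi_0,\dots,\chi_{n-1}\in H^1(K,\FF_p)=\mathrm{Hom}(\Gam_K,\FF_p)$. A \emph{defining system} for these characters consists of continuous cochains $\rho_{i,j}\colon\Gam_K\to\FF_p$, indexed by the pairs $0\le i<j\le n$ other than $(0,n)$, such that
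\begin{equation}\label{e:system}
\rho_{i,i+1}=\chi_i \quad\text{and}\quad \partial\rho_{i,j}=-\sum_{i<m<j}\rho_{i,m}\cup\rho_{m,j}.
\end{equation}
For $(i,j)=(0,n)$, the right-hand side of the second equation is then a cocycle. The classes of the cocycles so obtained form the \emph{Massey product} $\langle\chi_0,\dots,\chi_{n-1}\rangle\subseteq H^2(K,\FF_p)$. The product is said to be \emph{defined} when this set is non-empty, and to \emph{vanish} when it contains~$0$.

Following work of Hopkins and Wickelgren \cite{HoW15}, Mináč and Tân \cite{MT17,MT16} proposed the following constraint on absolute Galois groups.

\begin{conj}[Mináč, Tân]\label{c:massey}
Let $K$ be a field, $p$ a prime and $n\ge3$. Every defined Massey product of $n$ classes of $H^1(K,\FF_p)$ vanishes.
\end{conj}

The cases in which it has been proved include:
\begin{enumerate}
\item $n=3$, for all $K$ and $p$ \cite{Mat14,EM17,MT16};
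\item $n=4$ and $p=2$, for all $K$ \cite{MS25};
\item local fields \cite{MT17}, and fields of virtual cohomological dimension at most $1$, such as $\RR(t)$ \cite{PS18};
\item number fields, for all $n$ and $p$, by Harpaz and Wittenberg \cite{HW23}.
\end{enumerate}
Mináč, Tân and Tho \cite{MTT26} have recently disproved the conjecture for $n=4$ and every odd~$p$. Their fields are function fields of products of two Severi--Brauer varieties. The smallest of their examples over a number field has transcendence degree~$4$, and they ask how few variables over a number field suffice for failure \cite[\S1.3]{MTT26}. Put differently: does the theorem of \cite{HW23} extend to arithmetic fields of higher dimension, beginning with $\QQ(t)$?

\medskip
Our main result is that it does not. One variable is enough.

\begin{thm}\label{t:main}
Let $E_0$ be a tamely ramified finite extension of $\QQ_3$. Let $K$ be either a finitely generated subfield of $E_0$ that is not a number field, or the rational function field in one variable over $E_0$. Then there exist $b,c\in H^1(K,\FF_3)$ such that $\langle b,b,c,c\rangle$ is defined and does not vanish.
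\end{thm}

The theorem applies to $\QQ(t)$, where $b$ and $c$ are given by explicit formulae (Example~\ref{e:explicit}), and to $\QQ_3(t)$. It also applies to $k(t_1,\dots,t_d)$ for any $d\ge1$ and any number field $k$ with a tamely ramified place above~$3$. Together with \cite{HW23}, it shows that among the finitely generated subfields of $E_0$, Conjecture~\ref{c:massey} holds precisely for the number fields. In view of (1), (2) and (4), the length, the prime for that length, and the transcendence degree are all as small as possible. We do not settle the conjecture for all finitely generated fields, nor for $\QQ(t)$ at primes other than~$3$; see Remark~\ref{r:limits}.

The obstruction is the degree of a divisor on a $3$-adic disc. In \S\ref{s:product} we show that $\langle b,b,c,c\rangle$ is defined as soon as $b\cup c=0$. We also show that if it vanishes, the middle cochain $\rho_{1,3}$ can ramify, away from the branch locus of $b$ and $c$, only at points where $b$ is a multiple of $c$ and $c$ lifts to $\ZZ/9$. In \S\ref{s:disc} we turn this into a criterion for non-vanishing. It asks that every such point of the disc have degree divisible by~$3$, while $\rho_{1,3}$ is forced to ramify along a divisor of degree prime to~$3$. In \S\ref{s:construction} we construct $b$ and $c$ meeting both requirements. The point is to take Kummer classes of functions that are $3$-adically close to~$1$, so that their values can be told apart by the depth of their wild ramification. The proof is completed in~\S\ref{s:proof}.

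Several ingredients come from earlier work. The study of inertia elements through their centralizers in the unitriangular group is modelled on the Brauer group computations of \cite{HW23}. Counting multiplicities of divisors was used by Merkurjev and Scavia \cite[\S6]{MS26} to obtain undefined Massey products, and in \cite{MTT26} to obtain non-vanishing ones. In those papers the divisibility of degrees comes from Brauer classes and extensions of the constant field. Here the curve is the line, and the divisibility comes from wild ramification.

\section{The Massey product \texorpdfstring{$\langle b,b,c,c\rangle$}{<b,b,c,c>} modulo 3}\label{s:product}

In this section, we determine when $\langle b,b,c,c\rangle$ is defined and we derive a local consequence of its vanishing. All fields have characteristic~$0$. We write $H^i(K)$ for $H^i(K,\FF_3)$, and $K_\chi$ for the extension of $K$ cut out by $\chi\in H^1(K)$. Products of $1$-cochains written without the symbol $\cup$ are pointwise products. We use the convention $\partial\rho(g,h)=\rho(g)+\rho(h)-\rho(gh)$.

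Let $\zeta$ be a primitive cube root of unity. When $\zeta\in K$, we denote by $(y)\in H^1(K)$ the Kummer character of $y\in K^*$, defined by $g(y^{1/3})=\zeta^{(y)(g)}y^{1/3}$. In this case we shall use two standard facts on cyclic algebras \cite[\S4.7]{GS06}: the class $\chi\cup(y)$ vanishes if and only if $y$ is a norm from $K_\chi$, and
\begin{equation}\label{e:kernel}
\mathrm{Ker}\big[H^2(K)\to H^2(K_\chi)\big]=\chi\cup H^1(K).
\end{equation}

For $\chi\in H^1(K)$, one has $\partial(\chi^2)=-2\,\chi\cup\chi=\chi\cup\chi$. We set
\[ \kappa(\chi)=[\chi\cup\chi^2+\chi^2\cup\chi]\in H^2(K). \]
The cocycle $(i,j)\mapsto ij^2+i^2j$ on $\FF_3$ defines, up to sign, the addition of Witt vectors of length~$2$. Hence $\kappa(\chi)$ is the obstruction to lifting $\chi$ to $\ZZ/9$. If $\zeta\in K$, then $\chi$ lifts to $H^1(K,\mu_9)$ by Kummer theory, and the classes of $\ZZ/9$ and $\mu_9$, as extensions of Galois modules, differ by $\pm(\zeta)$. Thus
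\begin{equation}\label{e:bockstein}
\kappa(\chi)=\pm\,\chi\cup(\zeta).
\end{equation}

Let $b,c\in H^1(K)$ and let $\ell$ be a cochain with $\partial\ell=-b\cup c$. The cochains $b\cup\ell-b^2\cup c$ and $\ell\cup c-b\cup c^2$ are cocycles. We denote their classes by
\[ \Phi(\ell)=[b\cup\ell-b^2\cup c],\qquad \Psi(\ell)=[\ell\cup c-b\cup c^2]. \]
Both results of this section rest on the following identity.

\begin{lem}\label{l:identity}
If $b+\eps c=0$ with $\eps=\pm1$, then $\Phi(\ell)-\eps\Psi(\ell)=\kappa(c)$.
\end{lem}

\begin{proof}
As $\partial\ell=\eps\,c\cup c$, we can write $\ell=\eps c^2+\psi$ with $\psi\in H^1(K)$. Then
\[ \Phi(\ell)=-\kappa(c)-\eps\,c\cup\psi,\qquad \Psi(\ell)=\eps\kappa(c)+\psi\cup c. \]
By graded commutativity, $\Phi(\ell)-\eps\Psi(\ell)=-2\kappa(c)=\kappa(c)$.
\end{proof}

\begin{prop}\label{p:defined}
Let $b,c\in H^1(K)$. If $b\cup c=0$, then $\langle b,b,c,c\rangle$ is defined.
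\end{prop}

\begin{proof}
Choose $\ell$ with $\partial\ell=-b\cup c$. We claim that there exist $z,z',z''\in H^1(K)$ such that
\begin{equation}\label{e:claim}
\Phi(\ell)+b\cup z=c\cup z',\qquad \Psi(\ell)-c\cup z=b\cup z''.
\end{equation}
As $[K(\zeta):K]$ is prime to $3$, corestriction and the projection formula reduce the claim to the case where $\zeta\in K$. For $\eps=\pm1$, apply Lemma~\ref{l:identity} over $K_{b+\eps c}$. By \eqref{e:kernel}, we obtain $z_\eps\in H^1(K)$ with
\[ \Phi(\ell)-\eps\Psi(\ell)-\kappa(c)=(b+\eps c)\cup z_\eps. \]
Set $z=z_1+z_{-1}$ and $z''=z_1-z_{-1}$. The sum and the difference of these two equations read
\[ \kappa(c)-\Phi(\ell)=b\cup z+c\cup z'',\qquad \Psi(\ell)=b\cup z''+c\cup z. \]
Since $\kappa(c)\in c\cup H^1(K)$ by \eqref{e:bockstein}, the claim follows.

Now let $\rho_{0,2}=-b^2+z'$, $\rho_{1,3}=\ell+z$ and $\rho_{2,4}=-c^2-z''$. These cochains satisfy \eqref{e:system}. By~\eqref{e:claim}, the cocycles $b\cup\rho_{1,3}+\rho_{0,2}\cup c$ and $b\cup\rho_{2,4}+\rho_{1,3}\cup c$ are coboundaries, which provides $\rho_{0,3}$ and $\rho_{1,4}$.
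\end{proof}

Let $\U$ be the group of upper unitriangular $5\times5$ matrices over $\FF_3$, with indices running from $0$ to~$4$. By a \emph{solution} for $(b,c)$ we shall mean a continuous homomorphism $\rho\colon\Gam_K\to\U$ with superdiagonal $(b,b,c,c)$. The equations \eqref{e:system}, including the one for $(i,j)=(0,4)$, say exactly that the $\rho_{i,j}$ are the entries of a solution. Hence $\langle b,b,c,c\rangle$ vanishes if and only if a solution exists; this is Dwyer's criterion \cite{Dwy75}.

\begin{prop}\label{p:local}
Let $F$ be a field containing $\zeta$ and let $b,c\in H^1(F)$. Let $\rho$ be a solution for $(b,c)$ over $F((T))$. If $\rho_{1,3}$ is non-zero on the inertia subgroup, then $b\in\FF_3c$ and $\kappa(c)=0$ in $H^2(F)$.
\end{prop}

\begin{proof}
Write $\Gam_{F((T))}=\widehat\ZZ(1)\rtimes\Gam_F$, choose a topological generator $\tau$ of $\widehat\ZZ(1)$ and set $\rho(\tau)=I+N$. As $b$ and $c$ are unramified, $N_{i,j}=0$ for $j-i\le1$. In particular $\rho(\tau)^3=I$. The hypothesis means that $N_{1,3}\ne0$.

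Since $\zeta\in F$, the matrices in $\rho(\Gam_F)$ commute with $N$. Looking at the entries $(0,3)$, $(1,4)$ and $(0,4)$, we find the following equalities of functions on $\Gam_F$:
\begin{gather*}
N_{1,3}\,b=N_{0,2}\,c,\qquad N_{2,4}\,b=N_{1,3}\,c,\\
N_{1,4}\,b+N_{2,4}\,\rho_{0,2}=N_{0,2}\,\rho_{2,4}+N_{0,3}\,c.
\end{gather*}
The first one shows that $b\in\FF_3c$. If $c=0$, we are done. Otherwise, the first two show that $b=-\eps c$ with $\eps=\pm1$ and that $N_{0,2}=N_{2,4}\ne0$. The third then shows that $\rho_{0,2}-\rho_{2,4}\in\FF_3c$.

On $\Gam_F$, write $\rho_{0,2}=-b^2+\psi$ and $\rho_{2,4}=-c^2+\psi'$ with $\psi,\psi'\in H^1(F)$. As $b^2=c^2$, we have $\psi-\psi'\in\FF_3c$. The equations \eqref{e:system} for $(0,3)$ and $(1,4)$ give $\Phi(\rho_{1,3})=c\cup\psi$ and $\Psi(\rho_{1,3})=\eps\,c\cup\psi'$. By Lemma~\ref{l:identity}, we conclude that $\kappa(c)=c\cup(\psi-\psi')=0$.
\end{proof}

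\section{A degree obstruction on a \texorpdfstring{$3$}{3}-adic disc}\label{s:disc}

We fix, in this section and the next, a tamely ramified finite extension $E$ of $\QQ_3$ that contains~$\zeta$. We set $\pi=\zeta-\zeta^2$, so that $\pi^2=-3$, and we normalize absolute values by $|3|=1/3$. Congruences between integral elements are taken modulo the maximal ideal. For an integral element $\gamma$ of a finite extension $F$ of $\QQ_3$, we denote by $\mathrm{tr}_F(\gamma)\in\FF_3$ the absolute trace of its residue class.

\begin{lem}\label{l:units}
Let $F$ be a tamely ramified finite extension of $E$ and let $y\in F^*$.
\begin{enumerate}[label=(\roman*)]
\item If $|y-1|=|\pi|$, then $y$ is not a cube.
\item If $y=1+3\gamma$ with $|\gamma|\le1$ and $\mathrm{tr}_F(\gamma)\ne0$, then $\kappa((y))\ne0$.
\item If $y=1+\pi^3\gamma$ with $|\gamma|\le1$ and $\mathrm{tr}_F(\gamma)\ne0$, then $y$ is not a cube.
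\end{enumerate}
\end{lem}

\begin{proof}
For $h\in F$, one has $(1+\pi h)^3=1+\pi^3(h^3-\pi h^2-h)$. If this equals $y$, then in case (i) we get $|\pi h|^3=|\pi|$, contrary to tameness. In case (iii) we get $|h|\le1$ and $\gamma\equiv h^3-h$, so that $\mathrm{tr}_F(\gamma)=0$.

In case (ii), suppose that $\kappa((y))=0$. By \eqref{e:bockstein}, the unit $y$ is a norm from $F(\mu_9)$. Hence $\Nm_{F/\QQ_3}(y)$ is a unit which is a norm from $\QQ_3(\mu_9)$, and therefore lies in $1+9\ZZ_3$. On the other hand, it equals $1+3\Tr_{F/\QQ_3}(\gamma)$ modulo~$9$. The reduction of $\Tr_{F/\QQ_3}(\gamma)$ is the product of $\mathrm{tr}_F(\gamma)$ with the ramification index of $F/\QQ_3$. This is non-zero, a contradiction.
\end{proof}

We shall work on the disc of radius $2$. The merit of this radius is that $2\notin3^{\QQ}$. Let
\[ \sB_E=\Big\{\,y=\sum_{i\in\ZZ}y_ix^i \;\Big|\; y_i\in E,\ |y_i|2^i\to0\text{ as }|i|\to\infty\Big\},\qquad \|y\|=\max_i|y_i|2^i. \]
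If $y\ne0$, the maximum is attained at a single index $s(y)$. It follows that $\sB_E$ is a field, complete for the absolute value $\|\cdot\|$, whose value group is contained in $3^\QQ\cdot2^\ZZ$, and that $s(y)$ is the exponent of $2$ in $\|y\|$. For a finite extension $E'/E$, one has $\sB_E\otimes_EE'=\sB_{E'}$.

Let $\sA\subset\sB_E$ be the subring of power series and $\sK\subset\sB_E$ its fraction field. By a \emph{point} we mean a closed point $P$ of the affine line over $E$ such that $|x(P)|<2$. It defines a discrete valuation $v_P$ of $\sK$ with residue field $E(P)$, and $|y(P)|\le\|y\|$ for $y\in\sA$. By Weierstrass preparation (see \cite[Chapter~8]{Ked10}), a non-zero $y\in\sA$ is the product of a unit of $\sA$ with a polynomial of degree $s(y)$ whose roots have absolute value $<2$. Hence
\begin{equation}\label{e:degree}
s(y)=\sum_P\deg(P)\,v_P(y)\qquad\text{for all }y\in\sK^*,
\end{equation}
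where $\deg(P)=[E(P):E]$.

\begin{define}
A point $P$ is \emph{good} if $\deg(P)$ is prime to $3$.
\end{define}

Let $b\in\sK^*$ be a non-cube. Let $L=\sK(\theta)$, where $\theta^3=b$, and let $\sigma$ be the automorphism of $L/\sK$ such that $\sigma\theta=\zeta\theta$. Given $\beta\in L^*$, we set
\begin{equation}\label{e:cA}
c=\Nm_{L/\sK}(\beta),\qquad A=\sigma(\beta)\,\sigma^2(\beta)^2.
\end{equation}
The next lemma is the usual construction of Heisenberg extensions (see \cite{Sha99}).

\begin{lem}\label{l:heisenberg}
There is a cochain $\ell$ on $\Gam_\sK$ such that $\partial\ell=-(b)\cup(c)$ and $\ell|_{\Gam_L}=(A)$.
\end{lem}

\begin{proof}
Write $\chi=(b)$ and choose a cube root $r_i$ of $\sigma^i\beta$ for each $i\in\FF_3$. Define cochains $m_i$ by $g(r_{i-\chi(g)})=\zeta^{m_i(g)}r_i$. Then $m_i(gh)=m_i(g)+m_{i-\chi(g)}(h)$. Moreover $\sum_im_i=(c)$ and $m_i|_{\Gam_L}=(\sigma^i\beta)$. The cochain $\ell=\sum_i i\,m_i$ has the required properties.
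\end{proof}

\begin{prop}\label{p:criterion}
In the situation of \eqref{e:cA}, assume the following.
\begin{enumerate}
\item At every good point $P$, the functions $b$ and $c$ are units, and over $E(P)$ one has $(b(P))\notin\FF_3(c(P))$ or $\kappa((c(P)))\ne0$.
\item There is a point $P_0$ of degree $1$ such that $A$ has valuation $1$ at some place of $L$ above~$P_0$, and valuation $0$ at all places above the other good points.
\item There exist $b_\infty,c_\infty\in E^*$, independent in $E^*/E^{*3}$, such that $b/b_\infty$ and $c/c_\infty$ are cubes in~$\sB_E$.
\end{enumerate}
Then $\langle(b),(b),(c),(c)\rangle\subseteq H^2(\sK)$ does not contain $0$.
\end{prop}

\begin{proof}
Suppose that $\rho$ is a solution. The cochains $\rho_{1,3}$ and $\ell$ have the same coboundary, so that $\rho_{1,3}=\ell+(y)$ for some $y\in\sK^*$. Thus $\rho_{1,3}|_{\Gam_L}=(Ay)$. We shall compute $s(y)$ modulo~$3$ in two ways.

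Let $P$ be a good point. By (1), the extension $L/\sK$ is unramified at $P$, and Proposition~\ref{p:local} shows that $\rho_{1,3}$ vanishes on all inertia groups at~$P$. The valuation of $Ay$ at each place above $P$ is therefore divisible by~$3$. In view of (2) and \eqref{e:degree}, we obtain
\[ s(y)\equiv\sum_{P\text{ good}}\deg(P)\,v_P(y)\equiv-1\pmod 3. \]

On the other hand, restricting the equation \eqref{e:system} for $(1,4)$ to $\Gam_L$ yields $(Ay)\cup(c)=0$ in $H^2(L)$. Let $E'=E(b_\infty^{1/3})$ and $E''=E'(c_\infty^{1/3})$. By~(3), we have $L\otimes_\sK\sB_E=\sB_{E'}$, and adjoining a cube root of $c$ to this field produces its cubic extension $\sB_{E''}$. Hence $Ay$ is the norm of some $y'\in\sB_{E''}^*$. As conjugate elements over a complete field have the same absolute value, we get $\|Ay\|=\|y'\|^3$ and $\|A\|=\|\beta\|^3$. So $\|y\|$ is a cube in the group $3^\QQ\cdot2^\ZZ$, which means that $s(y)\equiv0\pmod3$. This is a contradiction.
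\end{proof}

\section{Construction of the characters}\label{s:construction}

We now exhibit functions to which Proposition~\ref{p:criterion} applies. The formulae are arranged so that the resulting characters descend to a field that does not contain~$\zeta$.

Let $q_0,a_0$ be units of $E$ such that
\begin{equation}\label{e:traces}
\mathrm{tr}_E(q_0)\ne0,\qquad \mathrm{tr}_E(a_0)\ne0,\qquad \mathrm{tr}_E(a_0/q_0)\ne0.
\end{equation}
Such units exist, since a vector space is not the union of two hyperplanes. Let $q,a\in\sA$ satisfy
\begin{equation}\label{e:close}
\|q-q_0\|<1/3,\qquad\|a-a_0\|<1/3.
\end{equation}
(For the field $\QQ(t)$, it will be enough to take $E=\QQ_3(\zeta)$ and $q=a=1$.) We fix an integer $m\ge2$ and consider the following elements of $\sA$, the square root being given by the binomial series:
\begin{equation}\label{e:t}
t=\pi\sqrt{1-3^{m-1}x},\qquad \eta=\frac{\pi+t}{2\pi},\qquad\ovl\eta=\frac{\pi-t}{2\pi}=1-\eta.
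\end{equation}
Thus $x=(t^2+3)/3^m$. As $\|\eta-1\|<1$ and $\eta\ovl\eta=3^{m-1}x/4$, the quotient $\ovl\eta/x$ belongs to $\sA$ and $\|\ovl\eta/x\|\le1/3$. We set
\begin{gather*}
Q=x^3-x-q,\qquad u=\frac{q(x^2-1)}{Q},\qquad f=\frac{xu}{a},\\
w=1+\eta u(\zeta-1+3x),\qquad \ovl w=1+\ovl\eta u(\zeta^2-1+3x),
\end{gather*}
and finally
\begin{equation}\label{e:bc}
b=\frac{1+\pi f}{1-\pi f},\qquad \beta=\frac{\theta-w}{\theta-\ovl w^{\,-1}},\qquad c=\Nm_{L/\sK}(\beta)=\frac{b-w^3}{b-\ovl w^{\,-3}}.
\end{equation}
Lemma~\ref{l:boundary} below shows that $b$ is not a cube, so that $L=\sK(\theta)$ is indeed a cubic extension.

\begin{prop}\label{p:construction}
The data \eqref{e:bc} satisfy the three assumptions of Proposition~\ref{p:criterion}.
\end{prop}

The proof occupies the rest of this section. It is convenient to write $c=c_1/c_2$, where
\[ c_1=\frac{b-w^3}{b-1},\qquad c_2=\frac{b-\ovl w^{\,-3}}{b-1},\qquad b-1=\frac{2\pi f}{1-\pi f}. \]

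\begin{lem}\label{l:estimates}
The functions $u$, $f$, $w$, $\ovl w$ and $c_2$ are regular at every good point, and their values there satisfy
\[ |u|\le\min(1,|x|^{-1}),\qquad|f|\le1,\qquad|w-1|\le|\pi|,\qquad|\ovl w-1|\le|\pi|,\qquad|c_2-1|<|\pi|^3. \]
The same inequalities hold for $\|\cdot\|$. At a good point, $|f|<1$ if and only if $|x|\le1$ and $x\equiv0$, $1$ or $-1$.
\end{lem}

\begin{proof}
By \eqref{e:traces}, the reduction of $X^3-X-q_0$ is irreducible over the residue field of $E$. It has no root in an extension of degree prime to~$3$. Hence $|Q|=\max(1,|x|)^3$ at every good point, and clearly $\|Q\|=\|x\|^3$. All the assertions follow, except the one on $c_2$. For this one, we use the identity
\[ c_2-1=\ovl w^{\,-3}(\ovl w-\zeta)(\ovl w-\zeta^2)\cdot\frac{\ovl\eta}{x}\cdot(\zeta^2-1+3x)\cdot\frac{a(1-\pi f)}{2\pi} \]
and the bounds $|\ovl w-\zeta^i|\le|\pi|$, $|\ovl\eta/x|\le|\pi|^2$ and $|\zeta^2-1+3x|<1$.
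\end{proof}

\begin{lem}\label{l:values}
The functions $b$, $c_1$, $c_2$ are units at all good points, and assumption~(1) holds.
\end{lem}

\begin{proof}
Let $P$ be a good point. The field $F=E(P)$ is tamely ramified over $E$. We evaluate all functions at~$P$. Lemma~\ref{l:estimates} shows that $b$ and $c_2$ are units.

Suppose first that $|f|=1$. Then $|b-1|=|\pi|$, while $|w^3-1|\le|\pi|^3$. Hence $|c_1-1|\le|\pi|^2$ and $|c-1|\le|\pi|^2$. For every $j\in\ZZ$ we thus have $|bc^j-1|=|\pi|$, and $(b)\notin\FF_3(c)$ by Lemma~\ref{l:units}(i).

Suppose now that $|f|<1$, so that $x\equiv0$, $1$ or $-1$. Let $\lambda=\zeta-1$. As $\lambda^3=3\pi$, we have $c_1=1-\frac32G$ in $\sK$, where
\[ G=a(1-\pi f)\cdot\frac{w-1}{\lambda u}\cdot\frac{w-\zeta}{\lambda x}\cdot\frac{w-\zeta^2}{\lambda}. \]
The three fractions are regular and integral at $P$. Indeed, as $u-1=x(1+qx-x^2)/Q$, one has
\begin{align*}
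\frac{w-1}{\lambda u}&=\eta\Big(1+\frac{3x}\lambda\Big)\equiv1,\\
\frac{w-\zeta}{\lambda x}&=\frac{1+qx-x^2}{Q}-\frac{\ovl\eta}{x}\,u+\frac{3\eta u}{\lambda}\equiv\frac{1+qx-x^2}{Q},\\
\frac{w-\zeta^2}{\lambda}&=-(1+\zeta)+\eta u\Big(1+\frac{3x}\lambda\Big)\equiv1+u.
\end{align*}
In all three residue classes of $x$, we have $Q\equiv-q_0$. If $x\equiv0$, then $u\equiv1$ and $G\equiv a_0/q_0$. If $x\equiv\pm1$, then $u\equiv0$ and $G\equiv\mp a_0$. Since $|c_2-1|<|3|$, it follows that $c=1+3\gamma$, where $\gamma$ is congruent to $a_0/q_0$ or to $\pm a_0$. The residue degree of $F/E$ being prime to~$3$, we deduce from \eqref{e:traces} that $\mathrm{tr}_F(\gamma)\ne0$. By Lemma~\ref{l:units}(ii), we conclude that $\kappa((c))\ne0$.
\end{proof}

\begin{lem}\label{l:boundary}
Assumption~(3) holds.
\end{lem}

\begin{proof}
Let us set
\[ f_\infty=\frac{q_0}{a_0},\qquad w_\infty=1+3q_0,\qquad b_\infty=\frac{1+\pi f_\infty}{1-\pi f_\infty},\qquad c_\infty=1-\frac{w_\infty^3-1}{b_\infty-1}. \]
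Then $|b_\infty-1|=|\pi|$ and $c_\infty=1+\pi^3\gamma$ with $\gamma\equiv-a_0/2\equiv a_0$. By Lemma~\ref{l:units}(i) and (iii), neither $c_\infty$ nor any $b_\infty c_\infty^j$ is a cube in $E$. So $b_\infty$ and $c_\infty$ are independent modulo cubes.

As $xu=q+q^2/Q$ and $\|Q\|=8$, it follows from \eqref{e:close} that $\|xu-q_0\|$ and $\|f-f_\infty\|$ are $<|\pi|^2$. Hence $\|b-b_\infty\|<|\pi|^3$. Next, we have
\[ w-w_\infty=\eta u(\zeta-1)+3(\eta xu-q_0). \]
Since $\|u\|=1/2<|\pi|$, this gives $\|w-w_\infty\|<|\pi|^2$, and therefore $\|w^3-w_\infty^3\|<|\pi|^4=|w_\infty^3-1|$. Consequently $\|c_1-c_\infty\|<|c_\infty-1|=|\pi|^3$. By Lemma~\ref{l:estimates}, we also have $\|c-c_\infty\|<|\pi|^3$. It remains to note that any $y\in\sB_E$ with $\|y-1\|<|\pi|^3$ is a cube, as the binomial series for $y^{1/3}$ converges.
\end{proof}

\begin{lem}\label{l:divisor}
Assumption~(2) holds, with $P_0$ the point $x=0$.
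\end{lem}

\begin{proof}
Let $P$ be a good point and $P'$ a place of $L$ above it. The functions $\zeta^j\theta-w$ and $\zeta^j\theta-\ovl w^{\,-1}$, whose quotient is $\sigma^j\beta$, are regular at $P'$. Their products over $j\in\{0,1,2\}$ are $(b-1)c_1$ and $(b-1)c_2$, both of which have valuation $v_P(f)$ by Lemma~\ref{l:values}. If $f(P)\ne0$, it follows that all the $\sigma^j\beta$ are units at $P'$.

The zeros of $f$ are the points $x=0,\pm1$. At these points $b=1$, so that $\theta(P')$ is a cube root of unity. If $x(P)=\pm1$, then $w(P)=\ovl w(P)=1$. Hence $\sigma^j\beta$ is a unit at $P'$ for the two values of $j$ such that $\zeta^j\theta(P')\ne1$. The third conjugate is a unit as well, since $c$ is.

At $P_0$ we have $u=\eta=1$, so that $w=\zeta$ and $\ovl w=1$. Moreover $v_{P_0}(f)=1$. Let $P'$ be the place where $\theta=1$. Among the six functions above, only $\zeta\theta-w$ and $\theta-\ovl w^{\,-1}$ vanish at~$P'$, each to order~$1$. Thus $\beta$, $\sigma\beta$, $\sigma^2\beta$ have valuations $-1$, $1$, $0$, and $A$ has valuation~$1$.
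\end{proof}

Lemmas~\ref{l:values}, \ref{l:boundary} and \ref{l:divisor} together prove Proposition~\ref{p:construction}.

\section{Proof of the main theorem}\label{s:proof}

It remains to realize the field $K$ as a field of functions on the disc, and to descend $(b)$ and~$(c)$ to it. Let $E_0$ and $K$ be as in Theorem~\ref{t:main}. We take $E=E_0(\zeta)$, which is again tamely ramified over $\QQ_3$.

\begin{lem}\label{l:embedding}
There exist an element $z\in K$ transcendental over $\QQ$, an integer $m\ge2$ and an embedding $K\hookrightarrow\sK$ such that the image of $\QQ[z]$ contains the element $t$ of \eqref{e:t}, as well as elements $q,a\in\sA$ satisfying \eqref{e:traces} and \eqref{e:close}.
\end{lem}

\begin{proof}
We first embed $K$ in the field of meromorphic functions on a closed disc $D$ over~$E$, in such a way that some $z\in K$ maps to the coordinate $Z$. If $K=E_0(z)$, this is clear. If $K\subset E_0$ is finitely generated, choose a transcendence basis $z=z_1,z_2,\dots,z_d$ and write $K=\QQ(z_1,\dots,z_d)(\xi)$. Map $z_1$ to $Z$, and $z_2,\dots,z_d$ to the corresponding constants of~$E$. By the implicit function theorem, the simple root $\xi\in E$ of its minimal polynomial extends to an analytic root on a small disc $D$ centred at $z_1\in E$. This gives the embedding.

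Let $k$ be a number field which is dense in $E$ and contains $\zeta$. Its primitive elements are dense in $E$, so that $k=\QQ(\alpha)$ for some $\alpha\in D(E)$. Choose $q_0,a_0\in k$ satisfying \eqref{e:traces}, and polynomials $t,q,a\in\QQ[Z]$ whose values at $\alpha$ are $\pi,q_0,a_0$. After adding the minimal polynomial of $\alpha$ to $t$ if necessary, we have $t'(\alpha)\ne0$. Then $t^2+3$ has a simple zero at~$\alpha$, and there is a convergent power series $\varphi$ over $E$ such that $\varphi(0)=\alpha$ and $t(\varphi(X))^2+3=X$.

For large $m$, the series $\varphi(3^mx)$ belongs to $\sA$, and it tends to $\alpha$ as $m\to\infty$. For large $m$, the substitution $Z=\varphi(3^mx)$ therefore embeds the meromorphic functions on $D$ in $\sK$, and the images of $q$ and $a$ satisfy \eqref{e:close}. The image of $t$ is the square root of $-3+3^mx$ with constant term $\pi$, as required.
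\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We apply Lemma~\ref{l:embedding} and set $K_0=\QQ(z)$, so that $K_0\subseteq K\subseteq\sK$. The field $K_0$ contains $t$, $q$, $a$, hence also $x$, $u$ and $f$. The functions $b$ and $c$ of \eqref{e:bc} thus belong to $K_0(\zeta)$.

Let $\iota$ be the non-trivial automorphism of $K_0(\zeta)/K_0$. It sends $\pi$ to $-\pi$ and exchanges $w$ and~$\ovl w$. Therefore
\[ \iota(b)=b^{-1},\qquad \iota(c)=\frac{b^{-1}-\ovl w^{\,3}}{b^{-1}-w^{-3}}=(w\ovl w)^3c^{-1}. \]
As $\iota$ also inverts $\zeta$, the characters $(b),(c)\in H^1(K_0(\zeta))$ are invariant under $\iota$. They hence come from unique elements of $H^1(K_0)$, which we denote in the same way.

Since $c$ is the norm of $\beta\in K_0(\zeta,\theta)$, the class $(b)\cup(c)$ vanishes over $K_0(\zeta)$, and so over $K_0$. By Proposition~\ref{p:defined}, the product $\langle(b),(b),(c),(c)\rangle$ is defined over $K_0$, and a fortiori over~$K$. By Propositions~\ref{p:criterion} and~\ref{p:construction}, it does not vanish over $\sK$. Hence it does not vanish over~$K$.
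\end{proof}

\begin{example}\label{e:explicit}
For $K=\QQ(t)$, we can take $E=\QQ_3(\zeta)$, $z=t$, $q=a=1$ and $m=2$. With $\pi=\sqrt{-3}$ and $\zeta=(-1+\pi)/2$, let
\[ x=\frac{t^2+3}{9},\qquad u=\frac{x^2-1}{x^3-x-1},\qquad w=1+\frac{\pi+t}{2\pi}\,u\,(\zeta-1+3x), \]
and let $\ovl w$ be the conjugate of $w$ over $\QQ(t)$. The Kummer characters of
\[ b=\frac{1+\pi xu}{1-\pi xu}\qquad\text{and}\qquad c=\frac{b-w^3}{b-\ovl w^{\,-3}} \]
descend to cubic characters of $\Gam_{\QQ(t)}$. The product $\langle(b),(b),(c),(c)\rangle$ is defined over $\QQ(t)$, and it does not vanish even over $\QQ_3(\zeta)(t)$.
\end{example}

\begin{rem}
This failure is invisible under specialization. A defining system in Example~\ref{e:explicit} spreads out over a dense open subset of the affine line over~$\QQ$. At each closed point of that subset it restricts to a defining system over a number field. By \cite{HW23}, the specialized product therefore vanishes over $\QQ(t_0)$ for all but finitely many algebraic numbers~$t_0$.
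\end{rem}

\begin{rem}\label{r:limits}
The prime $3$ is essential to our argument. For $p\ge5$, the cocycle $\chi\cup\chi^2+\chi^2\cup\chi$ is the coboundary of $-\chi^3/3$, and the second conclusion of Proposition~\ref{p:local} becomes empty. By~\eqref{e:bockstein}, the same happens for $p=3$ over fields that contain $\mu_9$. We do not know whether Conjecture~\ref{c:massey} fails for $\QQ(t)$ at some prime other than~$3$, nor whether it fails for every finitely generated field that is neither finite nor global.
\end{rem}

\end{document}
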